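\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thmi}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\newtheorem{construction}[lem]{Construction}
\newtheorem{rem}[lem]{Remark}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\cO}{\mathcal{O}}
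\newcommand{\hP}{\widehat{\Pi}}
\newcommand{\heading}[1]{\medskip\noindent\textbf{#1.}\ }

\title[\'Etale homotopy types in $p$-adic families]{\'Etale homotopy types in proper families of $p$-adic analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of Ehresmann's theorem for rigid spaces of mixed characteristic: a smooth proper morphism induces a fibration of profinite \'etale homotopy types, at all primes including $p$. For an arbitrary proper morphism we show that the same holds over each member of a Zariski stratification of the base. The main tool is a compactness theorem of Montel type for finite \'etale coverings of fixed degree.
\end{abstract}

\maketitle

\section{Introduction}

Fix a complete non-archimedean extension $K$ of $\mathbf{Q}_p$. Every rigid $K$-space $X$ has a profinite \'etale homotopy type $\hP(X)$, which encodes its finite \'etale coverings together with the cohomology of its finite local systems. In this paper we determine how $\hP(X)$ varies when $X$ moves in a proper family. We make no assumption of algebraicity, and none on formal models.

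\heading{Ehresmann's theorem}
A proper submersion of manifolds is a fiber bundle. Its fibers over a connected base are therefore homotopy equivalent, and their homotopy groups fit into a long exact sequence. For schemes, analogues of these statements go back to Grothendieck \cite[Expos\'e X]{SGA1} and Friedlander \cite{Friedlander}, and were revisited by Haine, Holzschuh and Wolf \cite{HHW}. In general one has to complete away from the residue characteristics.

For a smooth proper morphism $f\colon X\to S$ of rigid $K$-spaces, the cohomological part of Ehresmann's theorem is known. Huber \cite{Huber} proved that the functors $R^qf_*$ preserve $\mathbf{F}_\ell$-local systems for $\ell\neq p$. The case $\ell=p$ is much deeper. It rests on Scholze's finiteness theorem \cite{ScholzeHodge} and is found in \cite[\S10.5]{SW}. These results give no control over coverings whose group is, say, non-abelian simple of order divisible by $p$. Such a covering of one fiber extends to the nearby fibers, but it may be wildly ramified on a formal model, and it is not evident that it cannot degenerate further away. Our first result shows that it cannot, and that the whole of the homotopical statement holds.

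\begin{thmi}[See Theorem \ref{thm:main}]\label{thmi:smooth}
Let $f\colon X\to S$ be a smooth proper morphism of rigid $K$-spaces with $S$ connected. For every geometric point $\ov s$ of $S$, the sequence
\[
\hP(X_{\ov s})\longrightarrow \hP(X)\longrightarrow \hP(S)
\]
is a fiber sequence of profinite spaces. In particular, all geometric fibers of $f$ have the same profinite homotopy type.
\end{thmi}

After a choice of base point in $X_{\ov s}$, one obtains an exact sequence of profinite homotopy groups
\[
\cdots\to\pi_2(X)\to\pi_2(S)\to\pi_1(X_{\ov s})\to\pi_1(X)\to\pi_1(S)\to\pi_0(X_{\ov s})\to\pi_0(X).
\]
We deduce Theorem \ref{thmi:smooth} from a non-abelian form of the results of Huber and Scholze: the functor $f_*$ preserves locally constant sheaves of $\pi$-finite spaces (Theorem \ref{thm:lisse}).

When $f$ is only proper, Bhatt and Hansen \cite{BH} proved that the higher direct images of a finite abelian local system are Zariski-constructible. We obtain the homotopical counterpart, with a single stratification that works for all coefficients.

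\begin{thmi}[See Theorem \ref{thm:strat}]\label{thmi:proper}
Let $f\colon X\to S$ be a proper morphism of rigid $K$-spaces with $S$ affinoid. There is a finite partition of $S$ into connected Zariski locally closed subspaces, over each of which the conclusion of Theorem~\ref{thmi:smooth} holds. In particular, the geometric fibers of $f$ have only finitely many profinite homotopy types.
\end{thmi}

\heading{Normal families of coverings}
Montel's theorem says that a bounded family of holomorphic functions is relatively compact. The source of the results above is a similar property of coverings, in which the only bound needed is one on the degree. We express it using the products of points familiar from the $v$-topology (see e.g.\ \cite{Gleason}).

\begin{thmi}[See Theorem \ref{thm:montel}]\label{thmi:montel}
Let $X\to S$ be smooth and proper with $S$ affinoid. Let $(t_i)_{i\in I}$ be any family of rank one geometric points of $S$, and let $P\to S$ be their product. Then every family of finite \'etale coverings $Y_i\to X_{t_i}$ of the same degree extends uniquely to a finite \'etale covering of $X_P$.
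\end{thmi}

To prove this we show that, locally on $X$, each $Y_i$ can be described by $d+1$ polynomials, where $d$ is the relative dimension, whose coefficients are bounded above and whose discriminants are jointly bounded below. Bounded functions separating the sheets exist on a perfectoid cover by almost purity. We bring them down by a normalized trace, of the kind used by Tate and in the theory of sousperfectoid rings of Hansen and Kedlaya (see \cite[\S6.3]{SW}), and we control the loss by Newton's identities. That wild ramification in characteristic zero is bounded in terms of the degree is an old principle. It appears in the work of Dwork and Robba \cite{DR} and in L\"utkebohmert's proof of the Riemann existence theorem \cite{Lut}.

Achinger, H\"ubner, Lara and Stix \cite{AHLS} record the question, which they attribute to Zavyalov, of whether the fundamental group of a smooth proper rigid space over $\mathbf{C}_p$ is topologically finitely generated, or even finitely presented. They prove finite generation for its tame quotient. We do not settle that question. Theorem \ref{thmi:smooth} shows that the answer depends only on the deformation class, and gives finite presentation for every deformation of an algebraic variety (Corollary \ref{cor:algebraic}).

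\subsection*{Notation and conventions}
Rigid spaces are regarded as adic spaces, and we normalize $|p|=p^{-1}$. On a uniform Banach algebra, $|\cdot|$ denotes the spectral norm. If $X$ is quasi-compact and separated, $[X]$ is its Berkovich space, and an \emph{overconvergent} open of $X$ is the preimage of an open of $[X]$. A \emph{geometric point} over $s\in S$ is a map $\ov s=\Spa(C,C^+)\to S$, where $C$ is a completed algebraic closure of $k(s)$ and $C^+$ extends $k(s)^+$. We use the following three facts.

\begin{enumerate}[(F1)]
\item An analytic adic space over $\mathbf{Q}_p$ has the same \'etale and finite \'etale sites as its diamond. If $Y=\varprojlim Y_j$ is a cofiltered limit of spatial diamonds, then the category of finite \'etale (resp.\ quasi-compact separated \'etale) $Y$-spaces is the colimit of the corresponding categories for the $Y_j$ \cite[Lemma 15.6 and Proposition 11.23]{ECD}. This applies to $X_{\ov s}=\varprojlim X_{S'}$, where $X\to S$ is proper and $S'$ runs over the affinoid \'etale neighborhoods of $\ov s$.
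\item If $X$ is proper over $\Spa(C,C^+)$, then $X$ and its restriction to $\Spa(C,C^\circ)$ have the same finite \'etale coverings. Indeed, the finite \'etale coverings of an affinoid $\Spa(A,A^+)$ depend only on $A$.
\item If $f\colon X\to S$ is a smooth proper morphism of rigid $K$-spaces and $M$ is a locally constant sheaf of finite abelian groups on $X$, then each $R^qf_*M$ is finite locally constant. By d\'evissage this is \cite[Corollary 6.2.3]{Huber} together with \cite[Theorem 10.5.1]{SW}.
\end{enumerate}

\section{Normal families of coverings}\label{s:montel}

This section is devoted to Theorem \ref{thmi:montel}. We first show that bounded families of functions extend over a product of points. We then find bounded equations for coverings, and combine the two statements. Throughout, $f\colon X\to S$ is a smooth proper morphism of rigid $K$-spaces and $S$ is affinoid.

\subsection{Products of points}

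\begin{construction}\label{cons:product}
Let $t_i\colon\Spa(C_i,C_i^\circ)\to S$, for $i$ in a set $I$, be rank one geometric points. Their \emph{product} is the affinoid perfectoid space
\[
P=\Spa(R,R^+),\qquad R^+=\prod_{i\in I}C_i^\circ,\qquad R=R^+[1/p],
\]
where $R^+$ has the $p$-adic topology. The maps $\cO(S)\to C_i$ preserve power-bounded elements, so they define a morphism $P\to S$. The clopen subsets of $P$ are the products $P_J$ of the subfamilies indexed by subsets $J\subseteq I$. The connected components of $P$ are the spaces
\[
P_\omega=\varprojlim_{J\in\omega}P_J=\Spa(C_\omega,C_\omega^+),
\]
where $\omega$ is an ultrafilter on $I$ and $C_\omega^+$ is the $p$-adic completion of the ultraproduct of the $C_i^\circ$. Thus $C_\omega^+$ is a valuation ring and $C_\omega$ is algebraically closed.

For an open $U\subseteq X$ we write $U_P$ and $U_i$ for its base changes to $P$ and to $t_i$. Each $U_i$ is clopen in $U_P$. Being smooth over $P$, the space $X_P$ is sousperfectoid, and in particular it is a uniform adic space \cite[\S6.3]{SW}.
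\end{construction}

\begin{lem}\label{lem:density}
Let $W\subseteq X_P$ be a non-empty open subset which is stable under specialization. Then $W$ meets some $X_i$. Consequently, if $U\subseteq X$ is an overconvergent open, the map $\cO(U_P)\to\prod_i\cO(U_i)$ is injective.
\end{lem}

\begin{proof}
The map $X_P\to P$ is open because it is smooth \cite[Propositions 23.11 and 24.4]{ECD}, and specializations lift along it because it is proper. The image of $W$ is therefore open and stable under specialization. Since each $P_\omega$ is a chain of specializations, the image contains some $P_\omega$. By quasi-compactness it contains $P_J$ for some $J\in\omega$, and hence some $t_i$.

For the second claim, apply the first to the non-vanishing locus of a function in the kernel. This locus is empty, so the function is zero by uniformity.
\end{proof}

We call an affinoid open $V\subseteq X$ a \emph{chart} if it is finite \'etale over a rational subset of a unit polydisc $\mathbf{B}^d_S$.

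\begin{lem}\label{lem:charts}
Let $x\in[X]$.
\begin{enumerate}[(a)]
\item The point $x$ has a basis of neighborhoods of the form $[V]$ with $V$ a chart.
\item For each such $V$ there are a surjection $\cO(S)\langle z_1,\dots,z_m\rangle\to\cO(V)$, a number $r<1$, and an overconvergent open $U\subseteq V$ of $X$ containing $x$, such that $|z_k|\leq r$ on $[U]$ for all $k$.
\end{enumerate}
\end{lem}

\begin{proof}
The morphism $[X]\to[S]$ is proper in the sense of Berkovich \cite{TemkinLocal}, so it has no boundary. It is therefore smooth in his sense \cite[Corollary 5.4.8]{Ducros}. Hence arbitrarily small open neighborhoods of $x$ are finite \'etale over open subsets of a relative affine space over $[S]$. After scaling the coordinates, the image of $x$ has a basis of neighborhoods which are rational subsets of the unit polydisc. This gives (a).

In (b), the absence of boundary implies that $x$ lies in the relative interior of $[V]$ over $[S]$. By \cite[\S2.5]{Berkovich}, there is a surjection as stated with $|z_k(x)|<1$ for all $k$. Any sufficiently small $U$ will then do.
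\end{proof}

Fix a chart $V$, let $T_1,\dots,T_d$ be the coordinates of the polydisc, and set
\[
A=\cO(V_P),\qquad A_\infty=A\,\widehat\otimes_{R\langle T\rangle}\,R\langle T^{1/p^\infty}\rangle=\widehat{\bigoplus_{a\in\Lambda}}\,A\cdot T^a,
\]
where $\Lambda=(\mathbf{Z}[1/p]\cap[0,1))^d$. The ring $A_\infty$ is finite \'etale over a rational localization of a perfectoid ring, so it is perfectoid. The Banach norms of $A_\infty$ and of its direct summand $A$ are thus equivalent to their spectral norms. It follows that there is a constant $c\geq1$ such that
\begin{equation}\label{eq:c}
\sup_a|\alpha_a|\leq c\,\Big|\sum_a\alpha_aT^a\Big|\qquad\text{for all }\ \sum_a\alpha_aT^a\in A_\infty .
\end{equation}
The idempotent of $R$ attached to $i\in I$ cuts out direct factors $A_i=\cO(V_i)$ of $A$ and $A_{i,\infty}$ of $A_\infty$. Therefore \eqref{eq:c} holds in every $A_{i,\infty}$, \emph{with the same constant $c$}. We let
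\[
\mc A=\Big(\prod_{i\in I}A_i^\circ\Big)[1/p]
\]
be the ring of bounded families of functions on the $V_i$.

\begin{lem}\label{lem:rho}
Let $U\subseteq V$ be as in Lemma \ref{lem:charts}(b). There is a unique ring homomorphism $\rho\colon\mc A\to\cO(U_P)$ such that $\rho((\alpha_i)_i)$ restricts to $\alpha_i$ on $U_i$ for all $i$. Its composite with $A\to\mc A$ is the restriction map.
\end{lem}

\begin{proof}
By Lemma \ref{lem:density}, it is enough to extend a given family $(\alpha_i)\in\prod A_i^\circ$ to a function on $U_P$. The map $R\langle z\rangle\to A$ is a surjection of Banach spaces, and the $\alpha_i$ lie in the bounded subset $A^\circ$. By the open mapping theorem they have lifts
\[
\sum_\nu c_{\nu,i}z^\nu\in C_i\langle z\rangle
\]
with $|c_{\nu,i}|$ bounded independently of $\nu$ and $i$. The elements $c_\nu=(c_{\nu,i})_i$ then form a bounded subset of $R$. Since $|z_k|\leq r<1$ on $U$, the series $\sum c_\nu z^\nu$ converges on $U_P$, and its sum is the required function.
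\end{proof}

\subsection{Bounded equations for coverings}

We keep the chart $V$ and the constant $c$. If $B$ is a finite \'etale $A_i$-algebra of degree $n$ and $b\in B$, put
\[
\disc(b)=\det\big(\Tr(b^{k+l})\big)_{0\leq k,l<n}\in A_i .
\]
Its value at a $C_i$-point of $V_i$ with preimages $y_1,\dots,y_n$ is $\prod_{k<l}(b(y_k)-b(y_l))^2$.

\begin{prop}\label{prop:equations}
For every $n\geq1$ there is a number $\eta>0$ with the following property. For every $i\in I$ and every finite \'etale $A_i$-algebra $B$ of degree $n$, there exist $b_0,\dots,b_d\in B^\circ$ such that
\[
\max_{0\leq j\leq d}|\disc(b_j)(x)|\geq\eta\qquad\text{for all }x\in V_i(C_i).
\]
\end{prop}

We first treat one point at a time in Lemma \ref{lem:pointwise}, which is where characteristic zero is essential. A general position argument then reduces the number of functions to $d+1$.

\begin{lem}\label{lem:pointwise}
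There is a number $\eta>0$, depending only on $p$, $c$ and $n$, such that for all $i$ and $B$ as above and all $x\in V_i(C_i)$, some $b\in B^\circ$ satisfies $|\disc(b)(x)|\geq\eta$.
\end{lem}

\begin{proof}
Write $C=C_i$. A choice of compatible $p$-power roots of the $T_k(x)$ extends $x$ to a homomorphism $x'\colon A_{i,\infty}\to C$. Define
\[
\tau\colon A_{i,\infty}\to A_i,\qquad \tau\Big(\sum\alpha_aT^a\Big)=\sum x'(T^a)\,\alpha_a .
\]
This map is $A_i$-linear and satisfies $x\circ\tau=x'$. By \eqref{eq:c} we have $|\tau(\alpha)|\leq c|\alpha|$.

Put $B_\infty=B\otimes_{A_i}A_{i,\infty}$. By almost purity \cite[Theorem 7.9]{ScholzePerf}, the algebra $B_\infty^\circ$ is almost finite \'etale over $A_{i,\infty}^\circ$. Its base change along the surjection $x'\colon A^\circ_{i,\infty}\to C^\circ$ is almost finite \'etale over $C^\circ$, with generic fiber $C^n$. Hence the image of $B_\infty^\circ\to(C^\circ)^n$ contains $p(C^\circ)^n$. Choose $u_1,\dots,u_n\in C^\circ$ with distinct residues, and choose $b'\in B_\infty^\circ$ with image $(pu_1,\dots,pu_n)$. The element
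\[
\beta=(1\otimes\tau)(b')\in B
\]
takes the values $pu_1,\dots,pu_n$ on the fiber over $x$, because $x\circ\tau=x'$.

We claim that $|\beta|\leq cn$. The map $1\otimes\tau$ is $B$-linear and $\Tr\circ(1\otimes\tau)=\tau\circ\Tr$. For $k\geq1$ we therefore have $\Tr(\beta^k)=\tau(\Tr(\beta^{k-1}b'))$. Traces do not increase spectral norms, so
\[
|\Tr(\beta^k)|\leq c\,|\beta|^{k-1}.
\]
Let $e_1,\dots,e_n\in A_i$ be the elementary symmetric functions of the values of $\beta$ on the fibers, and let $e_0=1$. We have $|e_l|\leq|\beta|^l$, so Newton's identities
\[
ke_k=\sum_{l=1}^k(-1)^{l-1}e_{k-l}\Tr(\beta^l)
\]
give $|e_k|\leq c\,|k|^{-1}|\beta|^{k-1}\leq cn\,|\beta|^{k-1}$ for $1\leq k\leq n$. On the other hand $|\beta|=\max_{1\leq k\leq n}|e_k|^{1/k}$, as one sees at each point from the Newton polygon. For an index $k$ attaining the maximum we get $|\beta|^k\leq cn|\beta|^{k-1}$, which proves the claim.

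Finally, fix $m$ with $p^m\geq cn$ and take $b=p^m\beta$. Then $b\in B^\circ$, and $|\disc(b)(x)|=p^{-(m+1)n(n-1)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:equations}]
Let $\eta$ be as in Lemma \ref{lem:pointwise}, write $C=C_i$, and assume that $V_i$ is non-empty. As $C$ is algebraically closed and $A_i$, $B$ are reduced, the ring $A_i^\circ$ is topologically of finite type over $C^\circ$ and $B^\circ$ is a finite $A_i^\circ$-module \cite[\S6.4]{BGR}. Let $g_1,\dots,g_M$ be generators of this module, and consider the polynomial
\[
D(u)=\disc(u_1g_1+\dots+u_Mg_M)=\sum_\mu D_\mu u^\mu\in A_i^\circ[u_1,\dots,u_M].
\]
On the fiber over a given $x\in V_i(C)$, every element of $B^\circ$ agrees with a $C^\circ$-linear combination of the $g_k$. Lemma \ref{lem:pointwise} therefore gives
\begin{equation}\label{eq:coeff}
\max_\mu|D_\mu(x)|\geq\eta\qquad\text{for all }x\in V_i(C).
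\end{equation}
In particular the ideal $J=(D_\mu)_\mu$ of $A_i^\circ$ is open. Let $\mathfrak V\to\Spf A_i^\circ$ be the admissible blow-up of $J$. Its special fiber $Z$ is of finite type and of dimension at most $d$ over the residue field of $C$. The invertible ideal $J\cO_{\mathfrak V}$ restricts to a line bundle $\mc L$ on $Z$, which is generated by the sections $D_\mu$.

At each closed point of $Z$, the value of $D(u)$ in the fiber of $\mc L$ is thus a non-zero polynomial in the residue of $u\in(C^\circ)^M$. The residue field is infinite, so $u$ can be chosen such that the section $D(u)$ is non-zero at any prescribed finite set of closed points. Choose $u^{(0)},\dots,u^{(d)}$ successively, so that $D(u^{(j)})$ is non-zero at some point of each irreducible component of the common zero locus of the preceding sections. The dimension of this locus drops at each step. Hence $D(u^{(0)}),\dots,D(u^{(d)})$ generate $\mc L$, and so they generate $J\cO_{\mathfrak V}$. It follows that
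\[
\max_j|D(u^{(j)})(x)|=\max_\mu|D_\mu(x)|
\]
for all $x$. By \eqref{eq:coeff}, the elements $b_j=\sum_ku_k^{(j)}g_k$ have the required property.
\end{proof}

\subsection{The compactness theorem}

Write $\mathbf{F\acute{E}t}_n(Y)$ for the category of finite \'etale $Y$-spaces of degree $n$.

\begin{thm}\label{thm:montel}
For every $n\geq1$, restriction is an equivalence
\[
\mathbf{F\acute{E}t}_n(X_P)\longrightarrow\prod_{i\in I}\mathbf{F\acute{E}t}_n(X_i).
\]
The same holds for torsors under a finite group $G$.
\end{thm}

We prove full faithfulness in a local form, which will also allow us to glue.

\begin{lem}\label{lem:ff}
Let $W\subseteq X$ be an overconvergent open, and let $Y,Y'$ be finite \'etale over $W_P$. Every family of $W_i$-morphisms $Y|_{W_i}\to Y'|_{W_i}$ extends uniquely to a $W_P$-morphism $Y\to Y'$.
\end{lem}

\begin{proof}
Morphisms $Y\to Y'$ are the sections of a finite \'etale space $H\to W_P$. The locus where two sections differ is clopen in $W_P$, so uniqueness follows from Lemma~\ref{lem:density}.

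By uniqueness, existence may be checked on an overconvergent open cover of $W$. Take $U\subseteq V\subseteq W$ as in Lemma \ref{lem:charts}, and let $E$ be the finite \'etale $A$-algebra corresponding to $H|_{V_P}$. The given sections are $A$-algebra maps $E\to A_i$. They send $E^\circ$ into $A_i^\circ$, so they define an $A$-algebra map $E\to\mc A$. Composing with the map $\rho$ of Lemma \ref{lem:rho} gives the required section over $U_P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:montel}]
Let $Y_i\to X_i$ be coverings of degree $n$. By Lemma \ref{lem:ff}, extensions of this family over overconvergent opens glue canonically. It is therefore enough to construct an extension over $U_P$, for $U\subseteq V$ as in Lemma \ref{lem:charts}.

Let $B_i$ be the $A_i$-algebra corresponding to $Y_i|_{V_i}$, and put $\mc B=(\prod B_i^\circ)[1/p]$. Choose $b_{0,i},\dots,b_{d,i}\in B_i^\circ$ as in Proposition \ref{prop:equations}, and set
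\[
b_j=(b_{j,i})_i\in\mc B,\qquad \Delta_j=(\disc(b_{j,i}))_i\in\mc A .
\]
The characteristic polynomials of the $b_{j,i}$ form a monic polynomial $Q_j\in\mc A[w]$ with discriminant $\Delta_j$. Cramer's rule for the trace form shows that $\disc(b_{j,i})$ annihilates the kernel and the cokernel of the map $(A_i^\circ)^n\to B_i^\circ$ given by $1,b_{j,i},\dots,b_{j,i}^{n-1}$. Taking the product over $i$, we obtain
\[
\mc B[1/\Delta_j]\simeq\mc A[1/\Delta_j][w]/(Q_j).
\]
Thus $\Spec\mc B\to\Spec\mc A$ is finite \'etale of degree $n$ over the open set $\Omega$ on which some $\Delta_j$ is invertible.

The homomorphism $\rho$ induces a morphism of locally ringed spaces $U_P\to\Spec\mc A$. We claim that its image lies in $\Omega$. Consider the set of points of $U_P$ whose rank one generalization satisfies $|\rho(\Delta_j)|<\eta$ for all $j$. It is open and stable under specialization. Its intersection with $U_i$ is an open set without $C_i$-points, hence empty. So the whole set is empty by Lemma \ref{lem:density}, and the claim follows.

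Pulling back $\Spec\mc B$ now gives a finite \'etale covering of $U_P$. Its restriction to $U_i$ is $Y_i|_{U_i}$, since $U_i$ maps to the clopen subscheme $\Spec A_i$ and $\mc B\otimes_{\mc A}A_i=B_i$. This proves the first assertion.

If the $Y_i$ are $G$-torsors, then Lemma \ref{lem:ff} extends the actions to the resulting covering $Y$. It also extends the inverses of the isomorphisms $G\times Y_i\to Y_i\times_{X_i}Y_i$, so $Y$ is a $G$-torsor.
\end{proof}

\section{Finite coverings in smooth proper families}\label{s:torsors}

Here we show that the set of $G$-torsors on the fibers of a smooth proper morphism $f\colon X\to S$ is locally constant. Two ingredients are needed: torsors on a proper space do not move in families, and by \S\ref{s:montel} they cannot escape to infinity.

\subsection{Rigidity}

\begin{lem}\label{lem:sets}
If $Z\to X$ is finite \'etale, then the sheaf of sets $f_*Z$ is finite locally constant.
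\end{lem}

\begin{proof}
Inside the local system $\mathbf{F}_2[Z]$, the sheaf $Z$ consists of the sections $v$ with augmentation $1$ whose image under the diagonal map to $\mathbf{F}_2[Z\times_XZ]$ equals $v\otimes v$. As $f_*$ preserves limits, (F3) exhibits $f_*Z$ as a finite limit of finite locally constant sheaves.
\end{proof}

\begin{cor}\label{cor:rigid}
Let $G$ be a finite group and let $Y,Y'$ be $G$-torsors on $X$. The set of $s\in S$ with $Y_{\ov s}\simeq Y'_{\ov s}$ is clopen. The two torsors become isomorphic over a surjective finite \'etale cover of this set.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:sets} to $Z=\Isom_G(Y,Y')$. By (F1), the stalk of $f_*Z$ at $\ov s$ is the set of isomorphisms $Y_{\ov s}\to Y'_{\ov s}$.
\end{proof}

The next statement is proved by the usual argument of \cite[Expos\'e X]{SGA1}.

\begin{lem}\label{lem:field}
Let $C\subseteq C'$ be complete algebraically closed extensions of $K$, and let $Z$ be smooth and proper over $C$. Every $G$-torsor $Y$ on $Z_{C'}$ is pulled back from $Z$.
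\end{lem}

\begin{proof}
Each finite subset of $C'^\circ$ defines a map from a Tate algebra over $C$ to $C'$, and the quotient by its kernel is an affinoid integral domain $E$. These form a filtered system with $\colim E=C'$ and $\colim E^\circ=C'^\circ$. Hence $\Spa(C',C'^\circ)$ is the limit of the $\Spa(E,E^\circ)$ as a diamond. By (F1), the torsor $Y$ comes from a torsor $\mc Y$ on $Z\times T$ for one of the connected spaces $T=\Spa(E,E^\circ)$.

Choose $t\in T(C)$. By Corollary \ref{cor:rigid} over the base field $C$, the torsors $\mc Y$ and $\mc Y_t\times T$ become isomorphic over a surjective finite \'etale cover of $T$. The given $C'$-point of $T$ lifts to this cover, so $Y\simeq(\mc Y_t)_{C'}$.
\end{proof}

\subsection{Local constancy}

\begin{thm}\label{thm:R1}
Let $f\colon X\to S$ be a smooth proper morphism of rigid $K$-spaces and let $G$ be a finite group. The sheaf of sets $R^1f_*G$ is finite locally constant.
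\end{thm}

\begin{proof}
We may take $S$ affinoid. By (F1), the stalk of $R^1f_*G$ at a geometric point is the set of isomorphism classes of $G$-torsors on the fiber.

Fix a geometric point $\ov s$. Let $I$ be the set of pairs $i=(S_i,\mc Y_i)$, where $S_i$ is a connected affinoid \'etale neighborhood of $\ov s$ and $\mc Y_i$ is a finite set of isomorphism classes of $G$-torsors on $X_{S_i}$. Write $j\geq i$ if there is a map of neighborhoods $S_j\to S_i$ along which $\mc Y_i$ pulls back into $\mc Y_j$. Such a map is unique, and $I$ is directed.

We claim that for some $i$, every $G$-torsor on every geometric fiber of $X_{S_i}\to S_i$ is the restriction of a member of $\mc Y_i$. Granting this, the sheaf $R^1f_*G|_{S_i}$ is a quotient of the constant sheaf $\mc Y_i$. By Corollary \ref{cor:rigid} and the connectedness of $S_i$, two members of $\mc Y_i$ agree in this quotient either everywhere or nowhere. So the quotient is finite and constant, as required.

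Suppose that the claim fails. For each $i\in I$ choose a geometric point $t_i$ of $S_i$ and a torsor $Y_i$ on $X_{t_i}$ which is not the restriction of a member of $\mc Y_i$. By (F2) we may take $t_i$ of rank one. Let $P$ be the product of the $t_i$. By Theorem \ref{thm:montel} there is a $G$-torsor $Y$ on $X_P$ extending all the $Y_i$.

Choose an ultrafilter $\omega$ on $I$ containing every set $I_{\geq i}=\{j:j\geq i\}$. There are compatible maps $P_{I_{\geq i}}\to S_i$, and in the limit they give a map $P_\omega\to\ov s$. By Lemma~\ref{lem:field} and (F2), the restriction of $Y$ to $X_{P_\omega}$ is pulled back from $X_{\ov s}$. By (F1) it is pulled back from a torsor $Y'$ on $X_{S'}$, for some connected affinoid \'etale neighborhood $S'$ of $\ov s$. Put $i_0=(S',\{Y'\})$.

Now apply (F1) to $X_{P_\omega}=\varprojlim_{J\in\omega}X_{P_J}$. It gives a set $J\in\omega$, contained in $I_{\geq i_0}$, such that $Y$ and $Y'$ are isomorphic over $X_{P_J}$. For any $j\in J$, the torsor $Y_j$ is then the restriction of $Y'|_{X_{S_j}}$, which belongs to $\mc Y_j$. This contradicts the choice of $Y_j$.
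\end{proof}

\begin{rem}
Theorem \ref{thm:R1} is false over fields of characteristic $p$. One may take $G=\mathbf{Z}/p\mathbf{Z}$ and a connected family of elliptic curves with both ordinary and supersingular members. In Lemma \ref{lem:pointwise}, it is the division by $k$ in Newton's identities that fails.
\end{rem}

\section{Homotopy types in families}\label{s:homotopy}

We now pass from torsors to arbitrary locally constant coefficients, and from there to homotopy types. The passage from a base change theorem to a fiber sequence is modeled on the case of schemes \cite{Friedlander,HHW}.

\subsection{Recollections on lisse sheaves}

We refer to \cite[\S\S6.5 and 7.2]{HTT} and \cite[Appendix E]{SAG} for the following material. A space is \emph{$\pi$-finite} if it is truncated and has finitely many components and finite homotopy groups. A \emph{profinite space} is a pro-object in $\pi$-finite spaces. The profinite homotopy type of an adic space $Y$ is defined by
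\[
\Map(\hP(Y),F)=\Gamma(Y_{\text{\'et}},\underline F)\qquad\text{for all $\pi$-finite }F.
\]
An \'etale sheaf of spaces is \emph{lisse} if it is locally constant with $\pi$-finite values.

For truncated sheaves, descent along a finite cover is expressed by a finite limit, and so commutes with filtered colimits. Thus (F1) gives, for $f\colon X\to S$ proper and $\mc F$ lisse, the usual formula
\begin{equation}\label{eq:stalk}
(f_*\mc F)_{\ov s}\simeq\Gamma(X_{\ov s},\mc F).
\end{equation}

\begin{lem}\label{lem:formal}
\begin{enumerate}[(a)]
\item Finite limits of lisse sheaves are lisse.
\item Let $\mc E\to\mc B$ be a map of sheaves with $\mc B$ lisse. If its fiber over every local section of $\mc B$ is lisse, then $\mc E$ is lisse.
\item A truncated sheaf is lisse if its sheaf of components, and its homotopy sheaves at all local sections, are finite locally constant.
\end{enumerate}
\end{lem}

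\begin{proof}
A $\pi$-finite space $B$ has a CW structure with finitely many cells in each dimension. So for truncated $F$, the sheaf of maps $\underline B\to\underline F$ is constant with value $\Map(B,F)$. Finite diagrams of lisse sheaves are therefore locally constant, which gives (a).

In (b) we may work locally, and assume that $\mc B=\underline B$ with $B$ connected and that the fiber over a base point is a constant sheaf $\underline F$. Then $\mc E$ is classified by a map $\underline B\to\underline{B\Aut(F)}$, and this map is locally constant.

For (c), apply (b) to the Postnikov tower. Its layers are locally Eilenberg--MacLane sheaves of finite constant groups.
\end{proof}

\begin{definition}
A proper morphism $f\colon X\to S$ of rigid $K$-spaces is an \emph{Ehresmann morphism} if, for every \'etale $S'\to S$, direct image along $X_{S'}\to S'$ preserves lisse sheaves.
\end{definition}

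\subsection{Direct images of lisse sheaves}

\begin{thm}\label{thm:lisse}
Every smooth proper morphism $f\colon X\to S$ of rigid $K$-spaces is an Ehresmann morphism.
\end{thm}

\begin{proof}
The hypothesis is stable under base change, so we need only show that $f_*\mc F$ is lisse for every lisse $\mc F$ on $X$. We may assume that $S$ is affinoid and treat the finitely many components of $X$ separately. Then all stalks of $\mc F$ are equivalent.

Since $f_*$ preserves limits, Lemma \ref{lem:formal}(b) has the following consequence.
\begin{itemize}
\item[$(*)$] Let $\mc F\to\mc F'$ be a map with $f_*\mc F'$ lisse. Suppose that for every \'etale $S'\to S$ and every section of $\mc F'$ over $X_{S'}$, the fiber of $\mc F$ over this section has lisse direct image on $S'$. Then $f_*\mc F$ is lisse.
\end{itemize}

\emph{Step 1: sets and classifying stacks.} If $\mc F$ is a sheaf of sets, we use Lemma \ref{lem:sets}. Let $\mc F=BG$ for a finite group $G$. The sheaf of components of $f_*BG$ is $R^1f_*G$, which is finite locally constant by Theorem \ref{thm:R1}. The automorphism sheaf of a local section $Y$ is $f_*\Isom_G(Y,Y)$, which is finite locally constant by Lemma \ref{lem:sets}. So $f_*BG$ is lisse by Lemma \ref{lem:formal}(c).

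\emph{Step 2: abelian gerbes.} Suppose that the stalks of $\mc F$ are Eilenberg--MacLane spaces of an abelian group in degree $n\geq1$. Then $\mc F$ is banded by a finite locally constant abelian sheaf $M$, and it is the fiber product of two sections of $K(M,n+1)$, namely its class and zero \cite[\S7.2.2]{HTT}. The homotopy sheaves of $f_*K(M,n+1)$ are the $R^qf_*M$ with $0\leq q\leq n+1$. We conclude by (F3) and Lemma \ref{lem:formal}(a),(c).

\emph{Step 3: arbitrary gerbes.} Suppose that $\mc F$ is locally $BG$. Sending a local section $y$ to the sheaf of group isomorphisms $G\to\Aut(y)$ defines a map $\mc F\to B\Aut(G)$. The induced $\Out(G)$-torsor does not depend on $y$, so it descends to $X$. We obtain a map
\[
\mc F\longrightarrow\mc F'=X\times_{B\Out(G)}B\Aut(G),
\]
which is locally the map $BG\to B(G/Z(G))$. The sheaf $f_*\mc F'$ is lisse by Step 1 and Lemma \ref{lem:formal}(a). The fibers of $\mc F\to\mc F'$ are locally $BZ(G)$, so Step 2 and $(*)$ apply.

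\emph{Step 4: the general case.} For $n\geq1$, the fibers of $\tau_{\leq n}\mc F\to\tau_{\leq n-1}\mc F$ are covered by Step 3 if $n=1$ and by Step 2 if $n\geq2$. Starting from the sheaf of sets $\tau_{\leq0}\mc F$, we finish by induction on $n$ using $(*)$.
\end{proof}

\subsection{The fibration theorem}

\begin{thm}\label{thm:main}
Let $f\colon X\to S$ be an Ehresmann morphism, for instance a smooth proper one, with $S$ connected. For every geometric point $\ov s$ of $S$, the natural map
\[
\hP(X_{\ov s})\longrightarrow\hP(X)\times_{\hP(S)}\{\ov s\}
\]
is an equivalence. In particular, $\hP(X_{\ov s})$ is independent of $\ov s$ up to equivalence.
\end{thm}

\begin{proof}
Write $\hP(S)$ as a cofiltered system of pointed connected $\pi$-finite spaces $Q_\alpha$. Let $S_\alpha$ be the lisse sheaf on $S$ obtained by pulling back the base point along the tautological section of $\underline{Q_\alpha}$. Its stalk at $\ov s$ has a distinguished point. Denote by $\Phi$ the fiber product in the statement, so that $\Phi=\varprojlim_\alpha\hP(X)\times_{Q_\alpha}*$.

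Let $F$ be $\pi$-finite. Let $F_\alpha\to Q_\alpha$ be the direct image of $F$ along $*\to Q_\alpha$. Its fiber $\Map(\Omega Q_\alpha,F)$ is $\pi$-finite, hence so is $F_\alpha$. As in the proof of Lemma~\ref{lem:formal}, its formation commutes with passing to constant sheaves. By adjunction, both of the spaces
\[
\Map(\hP(X)\times_{Q_\alpha}*,F)\qquad\text{and}\qquad\Map_X(f^*S_\alpha,\underline F)
\]
are identified with the space of lifts of $\hP(X)\to Q_\alpha$ to $F_\alpha$. Passing to the colimit gives
\begin{equation}\label{eq:fiber}
\Map(\Phi,F)\simeq\colim_\alpha\Map_S(S_\alpha,f_*\underline F).
\end{equation}

For a lisse sheaf $\mc L$ on $S$, evaluation at the distinguished points gives a map
\[
\colim_\alpha\Map_S(S_\alpha,\mc L)\longrightarrow\mc L_{\ov s},
\]
and we claim that it is an equivalence. For constant $\mc L$ this is \eqref{eq:fiber} applied to the identity of $S$. In general, since $S$ is connected, $\mc L$ is classified by a map $\hP(S)\to B\Aut(\mc L_{\ov s})$. This map factors through some $Q_\alpha$, so $\mc L$ becomes constant over $S_\alpha$. The claim thus reduces to the constant case.

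By hypothesis $f_*\underline F$ is lisse. Combining \eqref{eq:fiber}, the claim, and \eqref{eq:stalk}, we find that the natural map
\[
\Map(\Phi,F)\longrightarrow(f_*\underline F)_{\ov s}\simeq\Map(\hP(X_{\ov s}),F)
\]
is an equivalence for all $F$. This is the first assertion. The second follows because any two points of the connected profinite space $\hP(S)$ are joined by a path.
\end{proof}

\begin{cor}\label{cor:algebraic}
Let $f\colon X\to S$ be smooth and proper, with $S$ connected and with connected geometric fibers. Suppose that one rank one geometric fiber is the analytification of an algebraic variety. Then there is a compact complex manifold $M$ such that $\hP(X_{\ov s})$ is the profinite completion of $M$ for every $\ov s$. In particular, every $\pi_1(X_{\ov s})$ is topologically finitely presented.
\end{cor}

\begin{proof}
Let $Z$ be the algebraic fiber. By rigid GAGA and \cite[Theorem 3.7.2]{Huber}, the variety $Z$ and its analytification have the same finite \'etale coverings and the same cohomology with finite locally constant coefficients. They therefore have the same profinite homotopy type. Descend $Z$ to a countable algebraically closed field and embed that field in $\mathbf{C}$. This does not change the profinite homotopy type, which is that of $M=Z(\mathbf{C})$ by \cite[Theorem 12.9]{AM}. Now apply Theorem \ref{thm:main}.
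\end{proof}

\subsection{Arbitrary proper morphisms}

Singular families are handled by resolution and the following form of descent.

\begin{lem}\label{lem:blowup}
Let $\pi\colon X'\to X$ be a proper morphism which is an isomorphism outside a Zariski closed subspace $\iota\colon Z\to X$. Put $Z'=\pi^{-1}(Z)$, and let $h\colon Z'\to X$ be the induced map. For every lisse sheaf $\mc F$ on $X$, the map
\[
\mc F\longrightarrow\pi_*\pi^*\mc F\times_{h_*h^*\mc F}\iota_*\iota^*\mc F
\]
is an equivalence.
\end{lem}

\begin{proof}
Both sides are locally truncated, so we may compare stalks at a geometric point $\ov x$ of $X$ using \eqref{eq:stalk}. The map $\ov x\to X$ either factors through $Z$ or misses it. In the first case $Z_{\ov x}=\ov x$ and $Z'_{\ov x}=X'_{\ov x}$. In the second, $X'_{\ov x}=\ov x$, while $Z_{\ov x}$ and $Z'_{\ov x}$ are empty. In both cases the stalk of the right-hand side is $\mc F_{\ov x}$.
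\end{proof}

\begin{thm}\label{thm:strat}
Let $f\colon X\to S$ be a proper morphism of rigid $K$-spaces with $S$ affinoid. There is a finite partition of $S$ into connected Zariski locally closed subspaces $S_1,\dots,S_N$ such that each $X_{S_k}\to S_k$ is an Ehresmann morphism. The geometric fibers of $f$ therefore have at most $N$ profinite homotopy types.
\end{thm}

\begin{proof}
Nilpotents do not affect \'etale sites, so we may assume that $S$ and $X$ are reduced. We claim that $f$ is an Ehresmann morphism over a dense Zariski open subset of $S$. We argue by induction on $\dim X$, starting from the empty space.

By resolution of singularities \cite{TemkinRes}, there is a proper map $\pi\colon X'\to X$ with $X'$ smooth over $K$ which is an isomorphism outside a Zariski closed subspace $Z$, where $Z$ and $Z'=\pi^{-1}(Z)$ have dimension less than $\dim X$. By the generic smoothness theorem of \cite{BH}, a proper map from a smooth rigid $K$-space to a reduced one is smooth over a dense Zariski open subset of the target. Combining this with Theorem \ref{thm:lisse} and the induction hypothesis, we find a dense Zariski open $U\subseteq S$ over which $X'\to S$, $Z\to S$ and $Z'\to S$ are all Ehresmann morphisms.

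Let $S'\to U$ be \'etale and let $\mc F$ be lisse on $X_{S'}$. Lemma \ref{lem:blowup} expresses the direct image of $\mc F$ on $S'$ as a fiber product of the direct images of its pullbacks to $X'_{S'}$, $Z_{S'}$ and $Z'_{S'}$. It is therefore lisse by Lemma \ref{lem:formal}(a), and the claim is proved.

The space $U$ has finitely many connected components, because a Zariski open subset of an irreducible rigid space is connected \cite[\S2.2]{Conrad}. Its complement is an affinoid of smaller dimension. Induction on $\dim S$ now gives the partition, and the last assertion follows from Theorem \ref{thm:main}.
\end{proof}

\end{document}
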